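\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\bm}{\mathbf m}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Gt}{\Gamma_{\mathrm{taut}}}
\newcommand{\FF}{\mathcal F}

\begin{document}

\title[Catalan arrangements are aspherical]{The extended Catalan arrangements of type $A$ are aspherical}
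\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $m$-Catalan arrangement consists of the hyperplanes $x_i-x_j=k$ with $|k|\le m$. Its dominant regions are those of the $m$-Shi arrangement, and they correspond to the partitions which are both $n$-cores and $(mn+1)$-cores. We prove that its complexified complement is a $K(\pi,1)$ for all $m$ and $n$, and that the fundamental group embeds in the pure braid group on $n(m+1)$ strands. We deduce that the $m$-Shi arrangement of type $A_2$ is a $K(\pi,1)$ for all $m$. The main ingredient is a theorem in plane topology: the fixed point free homeomorphisms between two Jordan domains with given boundary values form a space which is either empty or weakly contractible.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec-intro}

This paper shows that the complexified complement of the $m$-Catalan arrangement of type $A_{n-1}$ is aspherical for all $m$ and $n$, and that its fundamental group is a subgroup of a pure braid group. Both statements hold for every restriction of the arrangement as well.

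The extended Catalan and Shi arrangements are finite subarrangements of the affine Weyl arrangement, and they have the same dominant regions. In type $A$, Fishel and Vazirani \cite{FV} matched these regions with the simultaneous cores counted by Anderson \cite{An}. The cones of both families are free \cite{ER96,Yo}, but a free arrangement need not be a $K(\pi,1)$ \cite{ER95}. Falk and Randell \cite[Problem 3.17]{FR} asked which Shi arrangements are $K(\pi,1)$. The full affine arrangements are aspherical in every type \cite{PS}. However, M\"ucksch \cite[Theorem 1.4]{Mu} has recently found extended Shi and Catalan arrangements of types $D$, $E$ and $F$ which are not. The classical sufficient conditions, that the cone be simplicial \cite{De} or supersolvable \cite{Te}, apply to the $m$-Catalan arrangement of type $A_{n-1}$, $m\ge1$, only when $n\le 2$ or $(n,m)=(3,1)$. We know of no other case that had been settled in type $A$. Our theorem settles the Catalan family in this type. For the Shi family we obtain type $A_2$ for every $m$, and higher rank remains open.

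The idea is the following. A point of the complement is a collection of $n$ disjoint orbit segments $z_i,z_i+1,\dots,z_i+m$ of the translation $z\mapsto z+1$. Instead of moving the points, we hold them still and move the translation, allowing it to become any fixed point free homeomorphism of the plane which is standard at infinity. A sphere in the complement becomes a sphere of such homeomorphisms with finitely many prescribed values. To contract it, we draw a line through the points. We show that up to a contractible choice a fixed point free homeomorphism is determined by its restriction to this line. We then simplify the image of the line by removing bigons.

Le Roux \cite{LR} proved that the space of all orientation preserving fixed point free homeomorphisms of the plane retracts onto the translations. Our argument can be seen as a relative version of that result, although it does not use it. Removing intersections in families is a technique familiar from Hatcher's work \cite{Ha}.

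Section \ref{sec-arr} defines the arrangements, and Section \ref{sec-plane} collects the facts we need about homeomorphisms of the plane. Section \ref{sec-disc} treats fixed point free homeomorphisms between discs, and Section \ref{sec-arcs} carries out the removal of bigons. The main theorem is Theorem \ref{thm-main} in Section \ref{sec-main}. Section \ref{sec-shi} applies it to the Shi arrangement of type $A_2$. In Section \ref{sec-cores} we obtain classifying spaces whose cells are indexed by cores.

\section{The type $A$ Catalan and Shi arrangements}
\label{sec-arr}

\subsection{Notation}
For $m\ge1$, the \emph{$m$-Catalan arrangement} of type $A_{n-1}$ consists of the hyperplanes
$$x_i-x_j=k,\qquad 1\le i<j\le n,\quad k\in\Z,\quad -m\le k\le m,$$
in $\R^n$. The \emph{$m$-Shi arrangement} is obtained by omitting those with $k=-m$. A region is \emph{dominant} if $x_1>\dots>x_n$ on it. An arrangement is \emph{aspherical}, or a $K(\pi,1)$, if the complement of its complexified hyperplanes has $\pi_k=0$ for $k\ge2$. Passing to the subspace $\sum x_i=0$, or to the cone, changes the complement by a factor $\C$ or $\C^*$ and does not affect this property.

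We write $\Conf_N$ for the space of $N$-tuples of distinct points of $\C$. It is aspherical, and its fundamental group is the pure braid group $P_N$. The kernel of the map $P_{N+1}\to P_N$ which forgets a point is the fundamental group of the plane with $N$ punctures \cite{FaN}.

\subsection{Strings}
Let $\bm=(m_1,\dots,m_n)\in\Z_{\ge0}^n$ and $N=\sum_i(m_i+1)$. The \emph{$i$th string} of $z\in\C^n$ is $\{z_i,z_i+1,\dots,z_i+m_i\}$. Let $M(\bm)$ be the set of $z$ whose strings are pairwise disjoint, that is,
$$M(\bm)=\{z\in\C^n\mid z_i-z_j\notin\{-m_i,\dots,m_j\}\text{ for all }i<j\}.$$
Thus $M(m,\dots,m)$ is the complement of the $m$-Catalan arrangement. On any one of the removed hyperplanes two strings overlap, and their union is again a string. So this class of arrangements is closed under restriction. Listing all the points of all the strings defines a map
$$\iota\colon M(\bm)\to\Conf_N,\qquad \iota(z)=(z_j+l)_{1\le j\le n,\ 0\le l\le m_j}.$$

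\section{Homeomorphisms of the plane}
\label{sec-plane}

We identify $\C$ with $\R^2$, with coordinates $(x,y)$, and put $T(x,y)=(x+1,y)$. A \emph{disc} is the closed region bounded by a Jordan curve. A \emph{chord} of a disc is an embedded arc which meets the boundary exactly in its two ends. Spaces of maps carry the compact-open topology, and a \emph{family} is always continuous. A weakly contractible space is nonempty.

We use the following known facts.

\begin{enumerate}
\item[(F1)] (Alexander trick.) The group of homeomorphisms of a disc which fix the boundary pointwise is contractible.
\item[(F2)] (Schoenflies theorem with parameters.) An embedding of the circle in the plane extends to an embedding of the unit disc, and the extension can be chosen to depend continuously on the embedding.
\item[(F3)] (Weiss \cite[Lemma 2.2]{We}.) Let $Z\subseteq X\times Y$ be open, and suppose that every fiber of the projection $Z\to X$ is weakly contractible. Then the projection is a Serre fibration, and so a weak equivalence.
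\item[(F4)] (Brouwer \cite{Br,Fr}.) If an orientation preserving homeomorphism of the plane has no fixed point, then all of its forward and backward orbits are unbounded.
\end{enumerate}

Locally, (F2) is given by \cite[Theorem 2.1]{Ya}, and the local choices can be patched by (F1). Weiss states (F3) for all Serre microfibrations. By (F2), the space of systems of disjoint parametrized chords of a disc with prescribed ends, if nonempty, is a retract of the group in (F1). Hence it is contractible.

We also use the fixed point index. It is additive and invariant under conjugation and under homotopies with compact fixed set. The total index of $f$ inside a Jordan curve which contains no fixed point is the winding number of $f(z)-z$ along the curve.

\begin{proposition}
\label{prop-straighten}
Let $f_p$ be a family of fixed point free homeomorphisms of the plane, all equal to $T$ outside $[-R,R]^2$. Then $h_p=\lim_{k\to\infty}f_p^kT^{-k}$ is a family of homeomorphisms, and $f_ph_p=h_pT$.
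\end{proposition}

\begin{proof}
The point $f_p^kT^{-k}(x,y)$ is independent of $k$ once $x-k<-R$. So $h_p(z)$ is continuous in $(p,z)$, each $h_p$ is injective, and $f_ph_p=h_pT$. Also $h_p$ is the identity where $x<-R$ or $|y|>R$. A backward orbit of $f_p$ in the invariant strip $|y|\le R$ is bounded on the right, so by (F4) it enters the half-plane $x<-R$. Hence every point of the strip has the form $f_p^kh_p(z)=h_pT^k(z)$, and $h_p$ is onto. A continuous bijection of the plane is a homeomorphism.
\end{proof}

\section{Taut boundary maps}
\label{sec-disc}

Let $D$ and $D'$ be discs in the plane, and let $\varphi\colon\partial D\to\partial D'$ be an orientation preserving homeomorphism without fixed points. An \emph{extension} of $\varphi$ is a homeomorphism $f\colon D\to D'$ with $f|_{\partial D}=\varphi$. Its fixed points form a compact subset of $\Int D\cap\Int D'$. By (F1), the index of $f$ on each component of this open set depends only on $\varphi$. We call $\varphi$ \emph{taut} if all these indices vanish.

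Let $E(\varphi)$ be the space of fixed point free extensions of $\varphi$. It is empty unless $\varphi$ is taut. This section proves a strong converse.

\begin{theorem}
\label{thm-disc}
If $\varphi$ is taut, then $E(\varphi)$ is weakly contractible.
\end{theorem}

The proof shrinks $D$ and $D'$ until they are disjoint. Throughout, $f_p\in E(\varphi)$ denotes a family over a compact polyhedron $P$, which may be empty.

\subsection{Collars}
A \emph{shrinking} of $D$ is an isotopy of embeddings $\chi_t\colon D\to D$, $0\le t\le1$, such that $\chi_0=\mathrm{id}$ and $(z,t)\mapsto\chi_t(z)$ is injective on $\partial D\times[0,1]$.

\begin{lemma}
\label{lem-collar}
Let $\chi_t$ and $\psi_t$ be shrinkings of $D$ and $D'$. Suppose that $\psi_t\varphi(z)\ne\chi_t(z)$ for all $z\in\partial D$ and all $t$, and that $\psi_tf_p(z)\ne\chi_t(z)$ for all $z\in D$ and all $p,t$. Put
$$\varphi_1=\psi_1\varphi\chi_1^{-1}\colon\partial(\chi_1D)\to\partial(\psi_1D').$$
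Then $E(\varphi_1)$ embeds in $E(\varphi)$, and the family $f_p$ can be homotoped into the image.
\end{lemma}

\begin{proof}
The formula $f^\circ(\chi_tz)=\psi_t\varphi(z)$, $z\in\partial D$, defines a fixed point free homeomorphism between the two collars. Extension by $f^\circ$ gives the embedding. At time $t$ the homotopy is $\psi_tf_p\chi_t^{-1}$ on $\chi_tD$ and $f^\circ$ elsewhere.
\end{proof}

\subsection{Ears and lenses}
Call $(D,D')$ \emph{generic} if the boundaries meet in finitely many points and cross at each of them. In this subsection and the next, $(D,D')$ is generic with at least one crossing. After a homeomorphism of the plane we may think of both discs as polygons.

The arcs of $\partial D'\cap D$ are disjoint chords of $D$. They cut $D$ into pieces whose adjacency graph is a tree, and alternate pieces are the components of $D\cap D'$. A leaf of the tree is bounded by an arc of $\partial D$ and a single chord, its \emph{base}. We call the leaf a \emph{lens} if it is a component of $D\cap D'$, and an \emph{ear of $D$} otherwise. Ears of $D'$ are defined in the same way.

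Let $\Delta$ be a component of $D\cap D'$. It has $2r$ corners and $2r$ sides for some $r\ge1$, and it is a lens exactly when $r=1$. The sides lie alternately on $\partial D'$ and on $\partial D$, and we call them \emph{entrances} and \emph{exits} respectively. An entrance $b$ cuts off from $D$ a disc not containing $\Delta$, which is bounded by $b$ and an arc $b^*\subset\partial D$. Likewise an exit $a$ cuts off from $D'$ a disc bounded by $a$ and an arc $a^*\subset\partial D'$.

Choose a homeomorphism $\pi\colon\partial D\to\partial\Delta$ which fixes the exits pointwise and takes each $b^*$ to $b$. Choose $\pi'\colon\partial D'\to\partial\Delta$ which fixes the entrances pointwise and takes each $a^*$ to $a$. Then
$$\omega=\pi'\varphi\pi^{-1}$$
is an orientation preserving homeomorphism of $\partial\Delta$ which fixes no corner. Parametrize $\partial\Delta$ counterclockwise by $\R/\Z$, choose a lift $\tilde\omega$ to $\R$, and put $d(\theta)=\tilde\omega(\theta)-\theta$. For a side $\sigma=[\theta_0,\theta_1]$ put
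$$\nu(\sigma)=\lfloor d(\theta_1)\rfloor-\lfloor d(\theta_0)\rfloor .$$
This integer does not depend on the choices, because $d$ is never an integer at a corner. The sum of $\nu$ over all sides is zero. If $\nu(\sigma)\neq0$, then $\omega$ has a fixed point in the interior of $\sigma$. Replacing $\varphi$ by $\varphi^{-1}$ exchanges entrances with exits and changes the sign of $\nu$.

The next formula is of the same kind as Bell's relation between index and variation \cite{FMOT}.

\begin{lemma}
\label{lem-index}
The index on $\Delta$ is $\ind\Delta=1-\sum_b\nu(b)$, where $b$ runs over the entrances of $\Delta$.
\end{lemma}

\begin{proof}
The index is unchanged if we move $D$ and $D'$ by two orientation preserving embeddings which agree on $\Delta$. So we may assume that $\Delta=D\cap D'$ is the unit disc, that $D$ and $D'$ are star-shaped, and that $\pi$ and $\pi'$ are radial projections. Then $\ind\Delta$ is the winding number of $\varphi(z)-z=z(q-1)$ along $\partial D$, where $q=\varphi(z)/z$. The argument of $q$ is $d(\theta)$ full turns, so $q$ winds zero times around $0$. When $d(\theta)\in\Z$, we have $0<q<1$ if $\theta$ lies on an entrance and $q>1$ if it lies on an exit. Thus $q$ crosses the segment $(0,1)$ counterclockwise $\sum_b\nu(b)$ times, counted with sign, and it winds $-\sum_b\nu(b)$ times around $1$.
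\end{proof}

\begin{example}
A round disc and a nearby translate meet in a lens whose entrance has $\nu=1$, so the index is $0$. A square centered at the origin and its image under $(x,y)\mapsto(2x,y/2)$ meet in a rectangle with two entrances. Each has $\nu=1$, so the index is $-1$.
\end{example}

\begin{lemma}
\label{lem-ear}
If $\varphi$ is taut and there is no lens, then some ear of $D$ or of $D'$ has a base with $\nu=0$.
\end{lemma}

\begin{proof}
Suppose that every base of an ear has $\nu\ne0$. Using the tree of $D$, choose a component $\Delta$ and an entrance $b$ of $\Delta$ such that all other components of $D\cap D'$ lie in the disc cut off by $b$. Every other entrance of $\Delta$ is the base of an ear, and so contains a fixed point of $\omega$. There is such an entrance, since $r\ge2$. We may therefore choose the lift so that $d$ has a zero, and then $|d|<1$.

The sign of $d$ gives a direction at each corner. Call a corner \emph{good} if this direction points from the entrance to the exit, and \emph{bad} otherwise. A side has $\nu\neq0$ exactly when its corners are both good or both bad. For an entrance, $\nu$ is one less than the number of its good corners. By Lemma \ref{lem-index}, exactly $r+1$ corners are good.

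We claim that an exit $a$ which is not the base of an ear shares a good corner with $b$. The disc cut off from $D'$ by $a$ contains an ear of $D'$ whose base $a_1$ is an exit of another component $\Delta_1$. We have $a_1\subset b^*$, and $a_1^*$ lies in the interior of $a^*$. Since $\nu(a_1)\ne0$, the arc $\varphi(a_1)$ meets $a_1^*$. Hence $\omega$ sends some $\theta\in b$ into the interior of $a$. The arc from $\theta$ to $\tilde\omega(\theta)$ contains no fixed point of $\omega$, so $d$ has constant sign on it, and it cannot traverse an entrance other than $b$. It therefore passes directly from $b$ to $a$, through a good corner. This proves the claim.

It follows that the $2r-2$ corners not on $b$ are joined consecutively by bases of ears, so they are all good or all bad. As $r+1>2$, they are all good. Each corner of $b$ is good as well, either by the claim or because the base of an ear joins it to a good corner. So $2r=r+1$, which contradicts $r\ge2$.
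\end{proof}

\subsection{Moving a lens off itself}

\begin{lemma}
\label{lem-lens}
Let $\varphi$ be taut and let $\Delta$ be a lens with entrance $b$ and exit $a$. Then $\varphi(a)\cap\Delta=\emptyset$, and the family $f_p$ is homotopic in $E(\varphi)$ to a family with $f_p(\Delta)\cap\Delta=\emptyset$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-index}, $\nu(b)=1$ and $\nu(a)=-1$. So $\omega$ maps $a$ into its interior. This says that $\varphi(a)$ misses $b=\Delta\cap\partial D'$.

A \emph{front} is a parametrized chord $F$ of $\Delta$ joining the two corners. It cuts $\Delta$ into discs $F^-\supset b$ and $F^+\supset a$. We also allow $F=a$, with $F^-=\Delta$ and $F^+=a$. Call $F$ \emph{adapted} to $f$ if $f(F^+)\cap F^-=\emptyset$.

\smallskip\noindent\emph{Step 1. There is a family of fronts $F_{p,t}$, $0\le t\le 1$, adapted to $f_p$, with $F_{p,0}=a$ and $f_p(\Delta)\cap F_{p,1}^-=\emptyset$.}

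Let $\Sigma$ be the strip $|y|\le1$, and let $B=\Sigma\cap\{-1\le x\le1-y^2\}$. The arcs $a$ and $\varphi^{-1}(b)$ are disjoint, so there is an orientation preserving homeomorphism $\partial D\to\partial B$ taking them to the right and left sides of $B$. Map $\partial D'$ to $\partial(TB)$ so that $\varphi$ becomes $T$. These maps extend to homeomorphisms $D\to B$ and $D'\to TB$ which agree on $\Delta$ and identify it with
$$B\cap TB=\Sigma\cap\{0\le x\le 1-y^2\}.$$
Then $f_p$ becomes a map $B\to TB$, which extends by $T$ to a fixed point free homeomorphism $g_p$ of the plane.

Let $h_p$ be given by Proposition \ref{prop-straighten} for $g_p$, and let $u_p$ be the first coordinate of $h_p^{-1}$. The map $h_p$ is the identity where $x\le0$ or $|y|\geq1$. So $u_p=x$ for $x\le0$ and $u_p>0$ for $x>0$. Moreover $u_p\circ g_p=u_p+1$, and the sets $\Sigma\cap\{u_p\ge\tau\}$ are connected.

Put $H=\Sigma\cap\{x\le0\}$ and $\Lambda=H\cup\Delta$. For $\tau>0$ define
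\begin{align*}
K^+_{p,\tau}&=\Sigma\cap\big(\{x\ge1-y^2\}\cup\{u_p\ge\tau\}\big),\\
K^-_{p,\tau}&=\text{the component of }H\cup g_p^{-1}\big(\Lambda\cap\{u_p\le\tau\}\big)\text{ which contains }H.
\end{align*}
Since $g_p=T$ where $x\ge1-y^2$, the set $g_p^{-1}(\Lambda)$ misses that region. So $K^-_{p,\tau}$ and $K^+_{p,\tau}$ meet only in the two corners of $\Delta$, and each stays connected when the corners are deleted. Both have closed graphs as functions of $(p,\tau)$. For $K^-$ this holds because a Hausdorff limit of compact connected sets is connected.

Call a front $F\neq a$ \emph{$(p,\tau)$-admissible} if its interior misses $K^-_{p,\tau}\cup K^+_{p,\tau}$. Then $K^-_{p,\tau}$ lies to the left of $F$, and $K^+_{p,\tau}$ lies to the right. So the connected set $H\cup F^-$ is contained in $\Lambda\cap\{u_p\le\tau\}$. Its preimage under $g_p$ lies in $K^-_{p,\tau}$ and contains neither corner, so it misses $F^+$. Thus $F$ is adapted to $f_p$.

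Choose $\lambda<1$ so that the region $\Sigma\cap\{x\ge\lambda(1-y^2)\}$ misses every $g_p^{-1}(\Lambda)$, and let $F_*$ be the front $x=\lambda(1-y^2)$. The parabolas between $a$ and $F_*$ are adapted to every $f_p$. If $\tau_0$ exceeds all values of the $u_p$ on $\Delta$, then $F_*$ is $(p,\tau_0)$-admissible for every $p$. The compact sets $g_p(\Delta)\cap\Delta$ miss $b$, so there is $\varepsilon\in(0,\tau_0)$ with $u_p>\varepsilon$ on all of them. A $(p,\varepsilon)$-admissible front then satisfies $f_p(\Delta)\cap F^-=\emptyset$. It remains to choose admissible fronts continuously over $P\times[\varepsilon,\tau_0]$, starting from $F_*$ at $\tau_0$.

Fix two end segments of $F_*$ on which all $u_p<\varepsilon$, and let $Y$ be the space of fronts which agree with $F_*$ on these segments. The triples $(p,\tau,F)$ with $F$ admissible form an open subset $Z$ of $P\times[\varepsilon,\tau_0]\times Y$. We show that its fibers over $(p,\tau)$ are weakly contractible. The open set $U=\Int\Delta\setminus(K^-_{p,\tau}\cup K^+_{p,\tau})$ has connected complement, so its components are homeomorphic to the plane. In $\Int\Delta$, the set $K^-_{p,\tau}$ does not separate the two end segments, because it misses the interior of $F_*$. Neither does $K^+_{p,\tau}$, because it misses the points of $\Int\Delta$ near $b$. These are disjoint closed subsets of $\Int\Delta$, so by the Phragm\'en--Brouwer property their union does not separate the segments. The segments are therefore two disjoint proper rays in one component of $U$, and the fiber is the space of arcs which join them into a line. Any compact family of such arcs lies in a closed disc meeting each ray in a segment. After cutting along those segments they become chords with prescribed ends, so the family contracts.

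By (F3), the section $F_*$ of $Z$ over $P\times\{\tau_0\}$ extends over $P\times[\varepsilon,\tau_0]$. This completes Step 1.

\smallskip\noindent\emph{Step 2. The homotopy.}
We return to the original discs. Let $\Delta'\subset D'$ be a thin disc on the far side of $a$, with the same two corners, such that $\Delta'\cap D=a$. By (F2) there is a family of homeomorphisms $j=j_{p,t}$ of $D'$, fixing $\partial D'$ and supported in $\Delta\cup\Delta'$, with $j_{p,0}=\mathrm{id}$ and $j(\Delta)=F_{p,t}^-$.

Let $V\subset\Delta$ be the region between $a$ and a nearby front. By compactness we can take it so thin that
\begin{equation}
\label{eq-thin}
f_p\big(j(V)\cup F^+_{p,t}\big)\cap F^-_{p,t}=\emptyset\qquad\text{for all }p,t.
\end{equation}
By (F2) there is a family of homeomorphisms $\chi=\chi_{p,t}$ of $D$, fixing $\partial D$ and supported in $\Delta$, such that $\chi_{p,0}=\mathrm{id}$, $\chi=j$ on $\Delta\setminus V$, and $\chi(V)=j(V)\cup F^+_{p,t}$. Put $f_{p,t}=j^{-1}f_p\chi$, which is an extension of $\varphi$.

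A fixed point $z\in D\cap D'$ of $f_{p,t}$ satisfies $f_p(\chi z)=jz$. If $z\notin V$, then $\chi z=jz$ is a fixed point of $f_p$. If $z\in V$, the equation contradicts \eqref{eq-thin}. So $f_{p,t}\in E(\varphi)$. Finally,
$$f_{p,1}(\Delta)\cap\Delta=j^{-1}\big(f_p(\Delta)\cap F^-_{p,1}\big)=\emptyset.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{thm-disc}}
Let $P$ be a sphere or the empty set. We must show that $E(\varphi)$ is nonempty and that the family $f_p$ is null-homotopic.

First let $(D,D')$ be generic, and induct on the number of crossings. If there are none, the discs are disjoint, because nested discs give index $1$. Then (F1) applies.

Suppose there are crossings. We may exchange the two discs by inverting all maps. So by Lemmas \ref{lem-ear} and \ref{lem-lens} we may assume that the tree of $D$ has a leaf $e$, with base $b$, of one of two kinds:
\begin{enumerate}
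\item a lens, with $\varphi(e\cap\partial D)\cap e=\emptyset$ and $f_p(e)\cap e=\emptyset$ for all $p$;
\item an ear with $\nu(b)=0$, which is not adjacent to a lens.
\end{enumerate}
In the second case $d$ lies in the same interval $(k,k+1)$ at both ends of $b$. We choose $\pi$ on $b^*$ so that $\tilde\omega$ is affine on $b$. Then $\omega$ has no fixed point on $b$.

Take coordinates $(\theta,\xi)\in\partial D\times[0,2]$ on a collar of $D$, with $\xi=0$ on $\partial D$, in which
$$e=\{(\theta,\xi)\mid\theta\in e\cap\partial D,\ \xi\le\rho(\theta)\}.$$
Here $\rho\colon\partial D\to[0,1]$ is continuous and is positive exactly on the interior of the arc $e\cap\partial D$. We arrange that $\theta$ is constant along the other chords near their ends, and in the second case that $(\theta,\rho(\theta))=\pi(\theta)$ on $b^*$. Define $\bar\chi_t(\theta,\xi)=(\theta,\max(\xi,t\rho(\theta)))$, and let $\bar\chi_t$ be the identity off the collar. We claim that
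\begin{equation}
\label{eq-noco}
f_p(z)\ne\bar\chi_t(z)\ \text{ on }D,\qquad \varphi(z)\ne\bar\chi_t(z)\ \text{ on }\partial D.
\end{equation}
Only points moved by $\bar\chi_t$ need checking, and for these both $z$ and $\bar\chi_t(z)$ lie in $e$. This settles the first case. In the second case $e\cap D'=b$, so equality would force $t=1$ and would put the image of $z$ in $b\subset\partial D'$. Then $z\in b^*$ and $\varphi(z)=\pi(z)$, which gives a fixed point of $\omega$ on $b$. So \eqref{eq-noco} holds.

For small $\delta>0$, the formula
$$\chi_t(\theta,\xi)=\big(\theta,\ \max(\xi,\ t\rho(\theta)+t\delta+\delta\xi)\big)$$
defines a shrinking of $D$ uniformly close to $\bar\chi_t$. The curve $\partial(\chi_1D)$ is $\xi=\rho(\theta)+\delta$. It misses $b$ and crosses every other chord once near each end. Let $\psi_t$ shrink $D'$ across a much thinner collar, without changing this pattern of crossings. By \eqref{eq-noco} and compactness, Lemma \ref{lem-collar} applies. The new pair of discs is generic with two fewer crossings. Each component of $D\cap D'$ contains at most one component of the new intersection, and the map $f^\circ$ between the collars has no fixed point. So $\varphi_1$ is taut. By induction $E(\varphi_1)$ is weakly contractible, and the generic case follows.

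Now let $(D,D')$ be arbitrary. Shrink $D$ and $D'$ slightly along the radii of Riemann maps. By Sard's theorem the amounts can be chosen so that the new boundaries are transverse, and Lemma \ref{lem-collar} applies if they are small. To see that $\varphi_1$ is taut, fix any extension $f$ of $\varphi$. Choose a compact neighborhood $K$ of its fixed set in $\Int D\cap\Int D'$ whose intersection with each component is empty or connected. For a small shrinking, $K$ lies in the interiors of both new discs and contains all fixed points of $\psi_1f\chi_1^{-1}$. So each index of $\varphi_1$ is either zero or an index of $\varphi$. The generic case now finishes the proof. \qed

\section{Taut arcs}
\label{sec-arcs}

Fix $R>2$. Put $Q=[-R,R]^2$, $\Omega=Q\cap TQ$ and $L=\{0\}\times[-R,R]$. Let $A\subset(-R,R)$ be a finite union of disjoint closed intervals. Let $\alpha\colon A\to\Int\Omega$ be a smooth embedding which takes each interval to a horizontal segment with midpoint on $L$.

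Let $\Gamma$ be the space of chords $\gamma\colon[-R,R]\to\Omega$ such that
$$\gamma(\pm R)=(1,\pm R),\qquad\gamma|_A=\alpha,\qquad\gamma(t)\ne(0,t)\ \text{ for all }t.$$
An \emph{extension} of $\gamma$ is a homeomorphism $f$ of the plane which equals $T$ outside $Q$ and satisfies $f(0,t)=\gamma(t)$. Its fixed points lie in the \emph{faces} of $\gamma$, which are the components of $\Int\Omega\setminus(L\cup\gamma)$. Call $\gamma$ \emph{taut} if the index on every face is zero. Let $\Gt$ be the space of taut arcs, and let $\FF$ be the space of all fixed point free extensions of arcs in $\Gamma$.

\begin{proposition}
\label{prop-restrict}
The set $\Gt$ is open in $\Gamma$, and restriction to $L$ is a weak equivalence $\FF\to\Gt$.
\end{proposition}

\begin{proof}
By (F2), the space of all extensions is the product of $\Gamma$ with the group of homeomorphisms of $Q$ which fix $\partial Q\cup L$ pointwise. The space $\FF$ is open in this product. Let $Q^\pm$ be the two halves into which $L$ cuts $Q$. An arc $\gamma$ determines boundary maps $\varphi^\pm$ on $\partial Q^\pm$, and the fiber of $\FF$ over $\gamma$ is $E(\varphi^+)\times E(\varphi^-)$. The components of $\Int Q^\pm\cap\Int f(Q^\pm)$ are faces, and the other faces contain no fixed points. By Theorem \ref{thm-disc}, the fiber is weakly contractible if $\gamma$ is taut, and it is empty otherwise. So $\Gt$ is the image of $\FF$, which is open, and (F3) applies.
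\end{proof}

Write $v$ for the first coordinate of $\gamma$. A \emph{marking} of $\gamma$ is a sequence $-R=t_0<t_1\le\dots\le t_c<t_{c+1}=R$ such that $v(t_i)=0$ for $1\le i\le c$ and $(-1)^iv\ge0$ on $[t_i,t_{i+1}]$ for $0\le i\le c$. It is \emph{clean} if $v$ has no other zeros.

\begin{lemma}
\label{lem-constant}
In a path of cleanly marked arcs, if one arc is taut then all are.
\end{lemma}

\begin{proof}
Choose extensions continuously along the path. The line $L$ cuts $\Omega$ into two halves, and the nondegenerate arcs $\gamma[t_i,t_{i+1}]$ are noncrossing chords of these halves. All faces have index zero if and only if the total index is zero in each half and in both parts into which each chord cuts its half. Each of these totals is a winding number along a closed curve which varies continuously and contains no fixed point. This remains true when a chord shrinks to a point. So the totals are constant.
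\end{proof}

A marking can be made clean as follows. Put $K=\partial\Omega\cup\alpha(A)\cup\{\gamma(t_1),\dots,\gamma(t_c)\}$. For $0\le\eta\le\frac12$ define the \emph{push-off}
$$\gamma^\eta(t)=\gamma(t)+(-1)^i\,\eta\,\dist(\gamma(t),K)\,(1,0),\qquad t\in[t_i,t_{i+1}].$$
The maps $z\mapsto z\pm\eta\dist(z,K)(1,0)$ are homeomorphisms of $\Omega$, and $\gamma^\eta(t)\in L$ only if $\gamma^\eta(t)=\gamma(t)$. It follows that $\gamma^\eta\in\Gamma$. The push-off is continuous in the marked arc and in $\eta$. For $\eta>0$ its marking is clean, because the zeros of $v$ in $A$ are sign changes and hence marks.

\begin{proposition}
\label{prop-arcs}
Let $k\ge1$, and let $\gamma_p\in\Gt$, $p\in S^k$, be a smooth family of smooth embeddings, equal to $(1,t)$ near $t=\pm R$. Then the family is null-homotopic in $\Gt$.
\end{proposition}

\begin{proof}
\emph{Step 1. Bounding the crossings.}
Divide the closure of $[-R,R]\setminus A$ into short intervals $[a,b]$. On each, replace $\gamma_p$ by its linear interpolant plus $\delta(t-a)(b-t)(1,0)$ with $\delta>0$ small. This change is uniformly small in the Lipschitz norm. So the linear homotopy consists of embeddings, and it stays in the open set $\Gt$. The new family has the following property.
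\begin{equation}
\label{eq-finite}
\parbox{0.8\textwidth}{No $v_p$ vanishes on an interval, and the number of sign changes of $v_p$ is bounded.}
\end{equation}

We prove that any continuous family in $\Gt$ satisfying \eqref{eq-finite} is null-homotopic, by induction on the largest number $c$ of sign changes. Let $O$ be the set of $p$ for which $v_p$ has $c$ sign changes. For $p\in O$ they occur at well defined times $t_1<\dots<t_c$, which form a marking. Write $\gamma_p(t_i)=(0,s_i)$. Every nearby arc of the family has a sign change near each $t_i$, and so no others. Hence $O$ is open, and $t_i$ and $s_i$ are continuous on $O$.

Fix a continuous $\eta\colon S^k\to[0,\frac12]$ which is positive exactly on $O$. Deform $\gamma_p$, $p\in O$, through the push-offs $\gamma_p^{\sigma\eta(p)}$, $0\le\sigma\le1$. For each $p$ these are taut for small $\sigma$ by openness, and then for all $\sigma$ by Lemma \ref{lem-constant}. So we may assume the markings over $O$ are clean.

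\smallskip\noindent\emph{Step 2. Removable bigons.}
For $p\in O$, call an index $i$ with $1\le i<c$ \emph{removable} if
\begin{enumerate}
\item no $s_j$ lies strictly between $s_i$ and $s_{i+1}$;
\item $[t_i,t_{i+1}]$ misses $A$;
\item $t_i-s_i$ and $t_{i+1}-s_{i+1}$ have the same sign.
\end{enumerate}
The $s_i$ are distinct, $s_i\ne t_i$, and $t_i\notin\partial A$. So the set of removable indices is constant on each component of $O$. Put $g_i=t_{i+1}-t_i$, and let $g(p)$ be the minimum of $g_i$ over the removable $i$, with $\min\emptyset=\infty$.

We claim that $g(p)\to0$ whenever $p\in O$ tends to a point $p_*\notin O$. Pass to a subsequence on which all $t_i$ converge. If the limits of $t_0,\dots,t_{c+1}$ were distinct, then by \eqref{eq-finite} the function $v_{p_*}$ would have $c$ sign changes. So at least two of the $t_i$ have a common limit $t_*$, with $\gamma_{p_*}(t_*)=(0,s_*)$. Then $t_*\ne s_*$ and $t_*\neq\pm R$. Also $t_*\notin A$, since $v$ has just one zero in each interval of $A$, and it is interior. Among the $i$ with $t_i,t_{i+1}\to t_*$, take one minimizing $|s_{i+1}-s_i|$; we may assume it is the same all along the subsequence. It eventually satisfies (2) and (3). Suppose that, along a further subsequence, some $s_j$ lies between $s_i$ and $s_{i+1}$. One of the two arcs of $\gamma_p$ adjacent to $t_j$ is trapped between $\gamma_p[t_i,t_{i+1}]$ and $L$. Both of its ends tend to $(0,s_*)$, so both of its end times tend to $t_*$, as $\gamma_{p_*}$ is injective. This contradicts minimality. So $i$ is eventually removable, and the claim follows.

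Since $S^k$ is connected, there are two possibilities. Either every component of $O$ has a removable index, or $O=S^k$ and there is no removable index.

\smallskip\noindent\emph{Step 3. The first possibility.}
For $p\in O$, put $\mu_i=\max(0,2-g_i/g)$ if $i$ is removable and $\mu_i=0$ for all other integers $i$. Move the marks by
$$t_i(\lambda)=t_i+\lambda(\mu_i-\mu_{i-1}),\qquad\lambda\ge0.$$
The $i$th gap becomes $g_i+\lambda(\mu_{i+1}-2\mu_i+\mu_{i-1})$. If $\mu_i=0$, then $[t_i(\lambda),t_{i+1}(\lambda)]$ contains $[t_i,t_{i+1}]$. The gap at the first $i$ with $\mu_i=1$ decreases. So there is a first time $\lambda_*(p)>0$ at which a gap vanishes. It is continuous in $p$, because $1/\lambda_*=\max_i(2\mu_i-\mu_{i-1}-\mu_{i+1})/g_i$.

For removable $i$, let $\beta_i$ be the disc bounded by $\gamma_p[t_i,t_{i+1}]$ and a segment of $L$. By (1) it meets no other part of $\gamma_p$, and two such discs meet at most in a common corner. Let $\ell_i\colon[t_i,t_{i+1}]\to L$ be the affine path from $(0,s_i)$ to $(0,s_{i+1})$. By (3), $\ell_i(t)\ne(0,t)$. Put $\kappa_i(t)=\min(t-t_i,t_{i+1}-t)$. By (F2) there is a family of homeomorphisms $\Theta_i$ from the triangle under the graph of $\kappa_i$ onto $\beta_i$, with
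$$\Theta_i(t,0)=\ell_i(t),\qquad\Theta_i(t,\kappa_i(t))=\gamma_p(t).$$
For $0\le\lambda\le\lambda_*$, define $\gamma_{p,\lambda}$ on each removable interval $[t_i,t_{i+1}]$ by
$$\gamma_{p,\lambda}(t)=\Theta_i\Big(t,\ \max\big(0,\min(\kappa_i(t),\,t-t_i(\lambda),\,t_{i+1}(\lambda)-t)\big)\Big),$$
and let it equal $\gamma_p$ elsewhere. Then $\gamma_{p,\lambda}\in\Gamma$, using (2), and it differs from $\gamma_p$ only on intervals with $\mu_i>0$. If $t\in[t_i,t_{i+1}]$ and $\gamma_{p,\lambda}(t)\notin L$, then $t_i(\lambda)<t<t_{i+1}(\lambda)$ and the point is on the same side of $L$ as $\gamma_p(t)$. So the $t_i(\lambda)$ are a marking of $\gamma_{p,\lambda}$.

Now consider the homotopy
$$(\gamma_{p,\sigma\lambda_*(p)})^{\sigma\eta(p)},\qquad 0\le\sigma\le1,\quad p\in O.$$
For $\sigma>0$ its markings are clean. So it stays in $\Gt$, by openness and Lemma \ref{lem-constant}. If $\mu_i>0$ then $g_i<2g$, and $\beta_i$ lies in the convex hull of $\gamma_p[t_i,t_{i+1}]$. By Step 2 and uniform continuity, the displacement tends to zero as $p$ approaches the complement of $O$. So the homotopy extends to $S^k$, constant outside $O$. At $\sigma=1$, each arc over $O$ meets $L$ in fewer than $c$ points. The new family satisfies \eqref{eq-finite} with a smaller maximum, and induction applies.

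\smallskip\noindent\emph{Step 4. The second possibility.}
Here all $\gamma_p$ are cleanly marked with $c$ distinct marks. The following data are independent of $p$: the order of the $s_i$, the signs of the $t_i-s_i$, the component of $A$ or of its complement which contains each $t_i$, and the pairs $(t_i,s_i)$ with $t_i\in A$. The sequences $(t_i,s_i)$ with these data form a convex set. Contract them linearly to a point of this set. The contraction is realized by reparametrizing $\gamma_p$ piecewise linearly, fixing $A$, and by composing with maps $(x,y)\mapsto(x,\zeta(y))$ with $\zeta$ piecewise linear. These maps fix the horizontal segments $\alpha(A)$. So we may assume that the $t_i$ and $s_i$ are independent of $p$.

Cutting $\Omega$ along the tree $L\cup\alpha(A)$ leaves two discs. The rest of $\gamma_p$ is a system of disjoint chords in these discs with ends independent of $p$. Such systems form a contractible space, so the family contracts. All arcs in this step are cleanly marked, and they are taut by Lemma \ref{lem-constant}.
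\end{proof}

\section{Asphericity and the embedding in the pure braid group}
\label{sec-main}

We now convert a sphere of configurations into a sphere of homeomorphisms and apply the results above.

\begin{theorem}
\label{thm-main}
For every $\bm\in\Z^n_{\ge0}$, the space $M(\bm)$ is aspherical and $\iota_*\colon\pi_1M(\bm)\to P_N$ is injective. In particular, the $m$-Catalan arrangement of type $A_{n-1}$ and all of its restrictions are $K(\pi,1)$ arrangements, for all $m$ and $n$.
\end{theorem}

\begin{proof}
Let $k\ge1$, and let $z\colon S^k\to M(\bm)$ be a smooth map such that $\iota\circ z$ is null-homotopic. We show that $z$ is null-homotopic. Since $\Conf_N$ is aspherical, this proves both statements.

Choose distinct points $c_{j,l}$ on the line $x=0$, for $1\le j\le n$ and $0\le l\le m_j$, and a smooth homotopy from this constant configuration to $\iota\circ z$. Extend the velocities of the moving points to compactly supported vector fields which are constant near each point, and integrate. Precompose the result with a fixed diffeomorphism which rotates small discs about the $c_{j,l}$. This gives a smooth family of diffeomorphisms $g_p$, $p\in S^k$, supported in some square $[-R+2,R-2]^2$, and an $\varepsilon>0$, such that
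$$g_p(c_{j,l}+w)=z_j(p)+l+(\sqrt{-1})^{-l}\,w\qquad\text{for }|w|\le\varepsilon.$$
Put $f_p=g_p^{-1}Tg_p$. It has no fixed point, it equals $T$ outside $Q$, and
$$f_p(c_{j,l}+w)=c_{j,l+1}+\sqrt{-1}\,w\qquad\text{for }|w|\le\varepsilon,\ l<m_j.$$
Let $A$ be the set of $t$ for which $(0,t)$ is within $\varepsilon$ of some $c_{j,l}$ with $l<m_j$. Then $\alpha(t)=f_p(0,t)$ is independent of $p$ on $A$ and has the form required in Section \ref{sec-arcs}, and $f_p\in\FF$. By Propositions \ref{prop-restrict} and \ref{prop-arcs}, the family $f_p$ extends to a family in $\FF$ over the ball bounded by $S^k$.

Apply Proposition \ref{prop-straighten} to this extended family, and put $z'_j(p)=h_p^{-1}(c_{j,0})$. Every member of $\FF$ sends $c_{j,l}$ to $c_{j,l+1}$ for $l<m_j$. So $z'_j(p)+l=h_p^{-1}(c_{j,l})$ for $0\le l\le m_j$. These points are distinct, and hence $z'$ maps the ball to $M(\bm)$. For $p\in S^k$ we have
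$$h_p=\lim_{r\to\infty}g_p^{-1}T^rg_pT^{-r}=g_p^{-1},$$
because $g_p$ has compact support. So $z'=z$ on $S^k$.
\end{proof}

\begin{remark}
The cone over the $m$-Catalan arrangement of type $A_{n-1}$ is the locus of parameters at which the Calogero--Moser space of the wreath product $\Z_n\wr S_{m+1}$ is singular; see \cite{BST}. So the space of parameters at which it is smooth is aspherical.
\end{remark}

\section{The Shi arrangement of type $A_2$}
\label{sec-shi}

Lengthening the $i$th string by one point removes from $M(\bm)$ the hypersurfaces
$$H_j=\{z\in M(\bm)\mid z_j=z_i+m_i+1\},\qquad j\ne i.$$
The injectivity in Theorem \ref{thm-main} lets us remove only some of them.

\begin{theorem}
\label{thm-partial}
Fix $i$, and let $\bm^+$ be obtained from $\bm$ by adding $1$ to $m_i$.
\begin{enumerate}
\item The kernel of $\pi_1M(\bm^+)\to\pi_1M(\bm)$ is free.
\item For every set $J$ of indices different from $i$, the space $M(\bm)\setminus\bigcup_{j\in J}H_j$ is aspherical.
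\end{enumerate}
\end{theorem}

\begin{proof}
The $H_j$ are pairwise disjoint. On $H_j$ the $i$th and $j$th strings join to form one string. So $H_j$ is a space $M(\bm')$, and its map to $\Conf_N$ is the restriction of $\iota$. By Theorem \ref{thm-main}, $H_j$ is aspherical and $\pi_1H_j$ injects into $\pi_1M(\bm)$. In the universal cover $\widetilde M$ of $M(\bm)$, the preimage of $\bigcup_jH_j$ is therefore a disjoint union of contractible closed complex hypersurfaces $\widetilde H_\kappa$.

Let $X$ be their complement. It is a connected cover of $M(\bm^+)$, so it is aspherical, and $G=\pi_1X$ is the kernel in (1). Up to homotopy, restoring $\widetilde H_\kappa$ attaches one $2$-cell to $X$ along a meridian $\mu_\kappa$. Since $\widetilde M$ is contractible, the classes of the $\mu_\kappa$ are a basis of $H_1(X)$.

By Theorem \ref{thm-main}, $G$ embeds in the kernel of $P_{N+1}\to P_N$. So $G$ is the fundamental group of a covering surface $S$ of the plane with $N$ punctures. This proves (1), and it shows that $X\simeq S$. Along $H_j$ exactly two of the $N+1$ points collide, one of them being the new point. So $\mu_\kappa$ maps to a conjugate of a simple loop around one puncture, and in $S$ it is a loop around a puncture of $S$. Distinct $\kappa$ give distinct punctures, because the classes $[\mu_\kappa]$ are independent.

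The preimage in $\widetilde M$ of the space in (2) is obtained from $X$ by restoring some of the $\widetilde H_\kappa$. It is thus homotopy equivalent to $S$ with some punctures filled in. This is a connected orientable surface, and it has $H_2=0$ by the same independence. So it is aspherical.
\end{proof}

\begin{corollary}
\label{cor-shi}
The $m$-Shi arrangement of type $A_2$ is a $K(\pi,1)$ for every $m\ge1$.
\end{corollary}

\begin{proof}
Its complement is $M(m-1,m-1,m)$ with the hyperplane $z_1=z_2+m$ removed. Take $i=2$ and $J=\{1\}$.
\end{proof}

\begin{remark}
For $n\ge4$, reaching the $m$-Shi arrangement requires partially lengthening more than one string. Theorem \ref{thm-partial} does not cover this, and we do not know whether these arrangements are aspherical.
\end{remark}

\section{Core partitions}
\label{sec-cores}

Let $m\ge1$ and $n\ge 2$, and let $M=M(m,\dots,m)$. The symmetric group acts freely on $M$. Put $P_{n,m}=\pi_1M$ and $B_{n,m}=\pi_1(M/S_n)$. Theorem \ref{thm-main} turns the combinatorics of the arrangement into statements about these groups. An \emph{$(a,b)$-core} is a partition with no hook length divisible by $a$ or by $b$. For coprime $a$ and $b$ there are $\frac1{a+b}\binom{a+b}{a}$ of them \cite{An}.

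\begin{corollary}
\label{cor-groups}
\leavevmode
\begin{enumerate}
\item $B_{n,m}$ embeds in the braid group on $n(m+1)$ strands. So it is torsion free and linear. The group $P_{n,m}$ has a finite normal series with free quotients.
\item The Poincar\'e polynomial of $P_{n,m}$ is $\prod_{i=1}^{n-1}\big(1+(mn+i)t\big)$. The Euler characteristic of $B_{n,m}$ is $(-1)^{n-1}$ times the number of $(n,mn-1)$-cores.
\item $B_{n,m}$ has a classifying complex with one cell of dimension $n-k$ for each composition $n=n_1+\dots+n_k$ and each choice of an $(n_j,mn_j+1)$-core for every $j$. Its top cells are indexed by the $(n,mn+1)$-cores.
\end{enumerate}
\end{corollary}

\begin{proof}
The map $\iota$ is equivariant for an embedding $S_n\to S_{n(m+1)}$. So the embedding in (1) follows from Theorem \ref{thm-main}. Braid groups are torsion free and linear \cite{Bi,Kr}. For the last claim of (1), use Theorem \ref{thm-partial}(1) repeatedly to reach $M(0,\dots,0)=\Conf_n$, and then forget points one at a time.

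The polynomial in (2) is the Poincar\'e polynomial of $M$ \cite{ER96,OS}. Setting $t=-1$ and dividing by $n!$ gives $(-1)^{n-1}\frac1{mn+n-1}\binom{mn+n-1}{n}$.

For (3) we follow Fox and Neuwirth \cite{FoN}. The imaginary parts of $z\in\C^n$ determine an ordered partition of $\{1,\dots,n\}$ into $k$ blocks. We have $z\in M$ exactly when, for each block, the real parts lie in a region of the $m$-Catalan arrangement on that block. Fixing the blocks and the regions gives a convex stratum of codimension $n-k$. The union of the strata with at least $k$ blocks is open, and those with exactly $k$ blocks are closed submanifolds of it. So adding each stratum attaches, up to homotopy, one cell of dimension $n-k$. The group $S_n$ permutes the strata freely. An orbit is given by the block sizes $n_j$ and a dominant region for each block. These regions are the dominant regions of the $m$-Shi arrangement of type $A_{n_j-1}$, which correspond to $(n_j,mn_j+1)$-cores by the bijection of Fishel and Vazirani \cite{FV}.
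\end{proof}

\begin{example}
For $n=3$ and $m=2$, the group $B_{3,2}$ is a subgroup of the braid group on $9$ strands. There are three $(2,5)$-cores and twelve $(3,7)$-cores, so the classifying complex has one vertex, six edges and twelve $2$-cells. Its Euler characteristic is $1-6+12=7$, the number of $(3,5)$-cores.
\end{example}

\begin{thebibliography}{99}

\bibitem{An} J.~Anderson, \emph{Partitions which are simultaneously $t_1$- and $t_2$-core}, Discrete Math. \textbf{248} (2002), 237--243.

\bibitem{BST} G.~Bellamy, T.~Schedler and U.~Thiel, \emph{Hyperplane arrangements associated to symplectic quotient singularities}, arXiv:1702.04881.

\bibitem{Bi} S.~Bigelow, \emph{Braid groups are linear}, J. Amer. Math. Soc. \textbf{14} (2001), 471--486.

\bibitem{Br} L.~E.~J.~Brouwer, \emph{Beweis des ebenen Translationssatzes}, Math. Ann. \textbf{72} (1912), 37--54.

\bibitem{De} P.~Deligne, \emph{Les immeubles des groupes de tresses g\'en\'eralis\'es}, Invent. Math. \textbf{17} (1972), 273--302.

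\bibitem{ER95} P.~H.~Edelman and V.~Reiner, \emph{Not all free arrangements are $K(\pi,1)$}, Bull. Amer. Math. Soc. \textbf{32} (1995), 61--65.

\bibitem{ER96} P.~H.~Edelman and V.~Reiner, \emph{Free arrangements and rhombic tilings}, Discrete Comput. Geom. \textbf{15} (1996), 307--340.

\bibitem{FaN} E.~Fadell and L.~Neuwirth, \emph{Configuration spaces}, Math. Scand. \textbf{10} (1962), 111--118.

\bibitem{FR} M.~Falk and R.~Randell, \emph{On the homotopy theory of arrangements, II}, in: Arrangements (Tokyo, 1998), Adv. Stud. Pure Math. \textbf{27} (2000), 93--125.

\bibitem{FV} S.~Fishel and M.~Vazirani, \emph{A bijection between dominant Shi regions and core partitions}, European J. Combin. \textbf{31} (2010), 2087--2101.

\bibitem{FMOT} R.~Fokkink, J.~C.~Mayer, L.~G.~Oversteegen and E.~D.~Tymchatyn, \emph{Harold Bell and the plane fixed point problem}, preprint.

\bibitem{FoN} R.~Fox and L.~Neuwirth, \emph{The braid groups}, Math. Scand. \textbf{10} (1962), 119--126.

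\bibitem{Fr} J.~Franks, \emph{A new proof of the Brouwer plane translation theorem}, Ergodic Theory Dynam. Systems \textbf{12} (1992), 217--226.

\bibitem{Ha} A.~Hatcher, \emph{Homeomorphisms of sufficiently large $P^2$-irreducible $3$-manifolds}, Topology \textbf{15} (1976), 343--347.

\bibitem{Kr} D.~Krammer, \emph{Braid groups are linear}, Ann. of Math. (2) \textbf{155} (2002), 131--156.

\bibitem{LR} F.~Le~Roux, \emph{\'Etude topologique de l'espace des hom\'eomorphismes de Brouwer, I, II}, Topology \textbf{40} (2001), 1051--1087 and 1089--1121.

\bibitem{Mu} P.~M\"ucksch, \emph{On restrictions of $K(\pi,1)$-arrangements}, arXiv:2612.15027.

\bibitem{OS} P.~Orlik and L.~Solomon, \emph{Combinatorics and topology of complements of hyperplanes}, Invent. Math. \textbf{56} (1980), 167--189.

\bibitem{PS} G.~Paolini and M.~Salvetti, \emph{Proof of the $K(\pi,1)$ conjecture for affine Artin groups}, Invent. Math. \textbf{224} (2021), 487--572.

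\bibitem{Te} H.~Terao, \emph{Modular elements of lattices and topological fibration}, Adv. Math. \textbf{62} (1986), 135--154.

\bibitem{We} M.~Weiss, \emph{What does the classifying space of a category classify?}, Homology Homotopy Appl. \textbf{7} (2005), 185--195.

\bibitem{Ya} T.~Yagasaki, \emph{Homotopy types of homeomorphism groups of noncompact $2$-manifolds}, Topology Appl. \textbf{108} (2000), 123--136; arXiv:math/0010223.

\bibitem{Yo} M.~Yoshinaga, \emph{Characterization of a free arrangement and conjecture of Edelman and Reiner}, Invent. Math. \textbf{157} (2004), 449--454.

\end{thebibliography}

\end{document}
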